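\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath}
\usepackage[breaklinks]{hyperref}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\g}{\mathfrak g}
\newcommand{\vv}{\mathbf v}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\Ha}[1]{(\mathrm H_{#1})}
\DeclareMathOperator{\arsinh}{arsinh}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title{Banach spaces that embed coarsely into nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

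\begin{abstract}
A Banach space that embeds coarsely into a Hadamard space admits bi-Lipschitz snowflake embeddings with every exponent below half of its supremal type. A gap larger than $\sqrt2$ between two scales already suffices, and $\sqrt 2$ is sharp. Every noncommutative $L_p$ space with $p\le 2$ has an isometric snowflake embedding. In particular, all quadratic inequalities of nonpositive curvature hold for the trace norm with the squares removed.
\end{abstract}

\maketitle

\section{Introduction}

Banach spaces below are nonzero and real; complex spaces are viewed as real ones. Random variables are finitely supported, and $\e_1,\e_1',\e_2,\e_2',\ldots$ are independent uniform signs. A Banach space $F$ has type $p\in[1,2]$ if $(\E\|\sum\e_iv_i\|^2)^{1/2}\le T(\sum\|v_i\|^p)^{1/p}$ for some $T$ and all finite sequences in $F$. The supremum of these $p$ is denoted $p_F$. A \emph{Hadamard space} is a complete metric space $(\HH,d)$ in which any two points $x,y$ have a midpoint $m$ satisfying
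\begin{equation}\label{eq:cat}
\forall\, z\in\HH,\qquad d(z,m)^2+\frac14d(x,y)^2\le\frac12d(z,x)^2+\frac12d(z,y)^2 .
\end{equation}
We use \cite{BH99,Stu03} for Hadamard spaces and \cite{PX03} for noncommutative $L_p$ spaces.

We ask which Banach spaces can be placed inside a Hadamard space, and how faithfully. A map $f:F\to\HH$ is a \emph{coarse embedding} if $\omega(\|x-y\|)\le d(f(x),f(y))\le\Omega(\|x-y\|)$ for nondecreasing $\omega,\Omega:[0,\infty)\to[0,\infty)$ with $\omega(t)\to\infty$. It is a \emph{uniform embedding} if it is injective and both $f$ and $f^{-1}$ are uniformly continuous. A much weaker request is to distinguish just two scales. Let $\g(F)$ be the supremum of those $g$ for which there are a Hadamard space $\HH$, a map $f:F\to \HH$ and $R\ge1$ with
\begin{equation}\label{eq:gap}
\|x-y\|\le1\implies d(f(x),f(y))\le1,\qquad\quad \|x-y\|\ge R\implies d(f(x),f(y))\ge g .
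\end{equation}
A much stronger request is a bi-Lipschitz embedding of a snowflake. Given $a>0$, say that $F$ has property $\Ha a$ if there are $C\ge1$ and a map $f$ from $F$ to a Hadamard space with
\begin{equation}\label{eq:Ha}
\forall\, x,y\in F,\qquad \|x-y\|^a\le d(f(x),f(y))^2\le C\|x-y\|^a .
\end{equation}
Our first theorem says that the weak request implies the strong one.

\begin{theorem}\label{thm:main}
Every Banach space $F$ satisfies $\g(F)\in\{\sqrt2,\infty\}$, and the following are equivalent.
\begin{enumerate}
\item $\g(F)>\sqrt2$.
\item $F$ embeds coarsely into a Hadamard space.
\item $F$ embeds uniformly into a Hadamard space.
\item $F$ has $\Ha a$ for every $a\in(0,p_F)$.
\end{enumerate}
No Banach space $F$ has $\Ha a$ with $a>p_F$.
\end{theorem}

The second theorem provides new spaces with these properties.

\begin{theorem}\label{thm:nc}
Let $0<p\le2$ and let $\A$ be a von Neumann algebra. There are a Hadamard space $(\HH,d)$ and a map $f:L_p(\A)\to\HH$ such that
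\begin{equation}\label{eq:nc}
\forall\, x,y\in L_p(\A),\qquad d(f(x),f(y))^2=\|x-y\|_p^p .
\end{equation}
\end{theorem}

For commutative $\A$ this is due to Schoenberg~\cite{Sch38}, with $\HH$ a Hilbert space. Curvature is needed in general, because the Schatten classes $\mathsf S_p$ with $1\le p<2$ do not embed even coarsely into a Hilbert space (Remark~\ref{rem:notHilbert}). To our knowledge they are the first Banach spaces shown to embed coarsely into a Hadamard space but not into a Hilbert space.

\subsection{Geometric motivation}
Gromov~\cite{Gro93} asked for obstructions to coarse embeddings into infinite-dimensional spaces of nonpositive curvature. Expanders do not in general provide one~\cite{Kon12}. The first obstruction was found by Eskenazis, Mendel and Naor~\cite{EMN19}, who proved that a Banach space that embeds coarsely into a Hadamard space has cotype $2+\e$ for every $\e>0$. For Hilbertian targets there is a full theory. By \cite{AMM85,Ran06}, a Banach space embeds uniformly or coarsely into a Hilbert space exactly when it is isomorphic to a subspace of $L_0$, and Nikishin's factorization~\cite{Nik72} then produces snowflake embeddings. That theory rests on positive definite functions, which are unavailable here. Theorem~\ref{thm:main} is its counterpart in nonpositive curvature.

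A second motivation is the \emph{linearization} problem of Andoni, Naor and Neiman~\cite{ANN18}. Call a pair of nonnegative $n\times n$ matrices $(A,B)$ a \emph{Hadamard inequality} if
$$
\sum_{i,j=1}^nA_{ij}d(z_i,z_j)^2\le\sum_{i,j=1}^nB_{ij}d(z_i,z_j)^2
$$
for all points $z_1,\ldots,z_n$ of every Hadamard space. No explicit description of these inequalities is available; see~\cite{ANN18,Bac23,Toy24}. The problem is whether they remain true, up to a uniform constant, in other spaces once the squares are removed. In $\ell_\infty$ they do not~\cite{EMN19}. Naor and Oleszkiewicz~\cite{NO19} began the study of specific Banach spaces, including the trace class, for the basic Hadamard inequality
\begin{equation}\label{eq:bary}
\inf_{z\in\HH}\E\left[d(X,z)^2+d(Y,z)^2\right]\le\E\left[d(X,Y)^2\right]\qquad(X,Y\text{ independent}).
\end{equation}
The case $a=1$ of the next theorem treats all Hadamard inequalities at once.

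\begin{theorem}\label{thm:lin}
Let $F$ be a Banach space and $a\in[1,\infty)$. The following are equivalent.
\begin{enumerate}
\item There is $C\ge 1$ such that every Hadamard inequality $(A,B)$ satisfies
$$
\forall\, x_1,\ldots,x_n\in F,\qquad\sum_{i,j=1}^nA_{ij}\|x_i-x_j\|^a\le C\sum_{i,j=1}^nB_{ij}\|x_i-x_j\|^a .
$$
\item $F$ has $\Ha a$.
\item $\ell_a(F)$ embeds coarsely into a Hadamard space.
\end{enumerate}
\end{theorem}

The equivalence of (1) and (2) is the duality of~\cite{ANN18}. The new implication is (3)$\implies$(2), whose Hilbertian model is a theorem of Kalton~\cite{Kal85}. By Theorem~\ref{thm:main}, when $p_F>1$ linearization holds in $F$ if and only if $F$ itself embeds coarsely into a Hadamard space. By Theorem~\ref{thm:nc}, it holds in every noncommutative $L_1$ space with $C=1$. We also obtain the following classification.

\begin{corollary}\label{cor:mixed}
Let $p,q\in[1,\infty)$ and let $\A$ be an infinite-dimensional von Neumann algebra. Then $\ell_p(L_q(\A))$ embeds coarsely into a Hadamard space if and only if $p\le q\le2$.
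\end{corollary}

Thus cotype is not the only obstruction. For instance, $\ell_2(\ell_{3/2})$ is $2$-uniformly convex, yet $\g(\ell_2(\ell_{3/2}))=\sqrt2$.

\subsection{Probabilistic discussion}
Call $v_1,\ldots,v_n$ \emph{predictable} if each $v_k$ is an $F$-valued function of $\e_1,\ldots,\e_{k-1}$. Embeddability has the following linear consequences.

\begin{theorem}\label{thm:linear}
Suppose that $\g(F)>\sqrt2$. Then $F$ has cotype $2$. For every $a\in(0,p_F)$ there is $C$ such that all predictable sequences in $F$ satisfy
\begin{equation}\label{eq:dec}
\E\Big\|\sum_{k=1}^n\e_kv_k\Big\|^a\le C\,\E\Big\|\sum_{k=1}^n\e_k'v_k\Big\|^a .
\end{equation}
If $1<a<p_F$, then $F$ has an equivalent norm whose modulus of smoothness has power type $a$. In particular, $F$ is superreflexive if $p_F>1$.
\end{theorem}

The cotype assertion is a sharp form of the nonembedding theorem of~\cite{EMN19} for Hadamard targets: $\g(\ell_q)=\sqrt2$ for all $q>2$. The last assertion excludes the nonreflexive spaces of cotype $2$ and nontrivial type of~\cite{PX87}. In the noncommutative setting we get explicit constants.

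\begin{corollary}\label{cor:nc}
Let $0<p\le2$ and let $\A$ be a von Neumann algebra. All predictable sequences in $L_p(\A)$ satisfy
\begin{equation}\label{eq:ncdec}
\E\Big\|\sum_{k=1}^n\e_kv_k\Big\|_p^p\le2^{3-p}\,\E\Big\|\sum_{k=1}^n\e_k'v_k\Big\|_p^p .
\end{equation}
If $X,Y$ are independent $L_p(\A)$-valued random vectors, and $Z,Z'$ are arbitrarily dependent random vectors whose laws both equal the average of the laws of $X$ and $Y$, then
\begin{equation}\label{eq:coupling}
\E\|Z-Z'\|_p^p\le2\,\E\|X-Y\|_p^p .
\end{equation}
The constant $2$ in~\eqref{eq:coupling} is optimal.
\end{corollary}

Inequality~\eqref{eq:dec} is one of Garling's randomized martingale inequalities~\cite{Gar90}. It is known for UMD spaces and for commutative $L_1$ (see~\cite{CV11}); we are not aware of an earlier proof for the trace class. For $p=1$, the version of~\eqref{eq:coupling} in a general Banach space holds with constant $3$, by \cite[Theorem~1.1]{NO19}. That constant cannot be lowered: embed $K_{n,n}$ minus a perfect matching into $\ell_\infty$, take $X,Y$ uniform on its two sides, and let $Z'$ be the partner of $Z$ in the deleted matching.

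\begin{question}
Does $\g(F)=\infty$ imply $\Ha1$ when $p_F=1$? Is there a linear description of the spaces with $\g(F)=\infty$ that parallels the description by subspaces of $L_0$? We answer neither question. Our arguments also leave open the questions of~\cite{EMN19} on spaces of bounded geometry and on expanders, and the question of~\cite{ANN18} whether iterated barycenters yield all Hadamard inequalities up to constants.
\end{question}

\subsection{Hadamard kernels}
A \emph{Hadamard kernel} on a set $M$ is a function of the form $K(x,y)=d(f(x),f(y))^2$, where $f$ maps $M$ to a Hadamard space. We will build embeddings through their kernels, using the following standard facts.

\begin{lemma}\label{lem:kernel}
Let $M$ be a set.
\begin{enumerate}
\item The Hadamard kernels on $M$ form a convex cone that is closed under pointwise limits. A kernel is Hadamard if all its restrictions to finite subsets are.
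\item If $K$ is a Hadamard kernel, then so is $2-2\cos\min\{\sqrt K,\pi\}$.
\item Given a graph on $M$, the kernel that equals $0$ on the diagonal, $1$ on edges and $2$ elsewhere is Hadamard.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescalings, $\ell_2$-products and completed ultralimits of Hadamard spaces are Hadamard spaces, which gives (1). A Hadamard space is $\mathrm{CAT}(1)$, so its Euclidean cone is $\mathrm{CAT}(0)$ by Berestovskii's theorem \cite[II.1.12, II.3.14]{BH99}. The points at radius $1$ give (2).

For (3), assume that $M$ is finite. The union in $\R^M$ of the nonnegative orthants spanned by the cliques of the graph, with its length metric, is a Hadamard space by Gromov's flag criterion \cite[II.5.18]{BH99}. The basis vectors $e_x,e_y$ are at distance $\sqrt2$ if $x,y$ are adjacent. If they are distinct and nonadjacent, then no point of the space has both its $x$ and $y$ coordinates positive, so their distance is $2$.
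\end{proof}

By Riemann sums, part (1) also covers pointwise convergent integrals of continuous families of Hadamard kernels. Throughout, $\U$ is a fixed nonprincipal ultrafilter on $\N$.

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:lin}}

The proof has three steps. We replace the embedding by an isometric action of the additive group. We then move the base point to the barycenter of a Rademacher sum of nearly maximal penalized variance, which makes the orbit map H\"older at small scales. Finally, we integrate over all scales. The first step follows the averaging of~\cite{AMM85}. The second adapts the exhaustion argument behind Nikishin's theorem, with the variance inequality playing the role it has in the martingale argument of~\cite{EMN19}.

Suppose that the additive group of a Banach space $E$ acts isometrically on a Hadamard space $(\KK,D)$. Write $\ell_b(x)=D(x\cdot b,b)$ for $b\in\KK$ and $x\in E$. The function $\ell_b$ is even and subadditive, and $\ell_b(x-y)^2$ is a Hadamard kernel on $E$. Apply~\eqref{eq:bary} with $X$ uniform on $\{b,(x+y)\cdot b\}$ and $Y$ uniform on $\{x\cdot b,y\cdot b\}$. This gives
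\begin{equation}\label{eq:par}
\frac12\ell_b(x+y)^2+\frac12\ell_b(x-y)^2\le\ell_b(x)^2+\ell_b(y)^2 .
\end{equation}
By induction, every predictable sequence, and in particular every deterministic one, satisfies
\begin{equation}\label{eq:enflo}
\E\,\ell_b\Big(\sum_{k=1}^n\e_kv_k\Big)^2\le\sum_{k=1}^n\E\,\ell_b(v_k)^2 .
\end{equation}

\begin{lemma}\label{lem:action}
Let $f:E\to\HH$ satisfy $\sup_yd(f(y+x),f(y))<\infty$ for every $x\in E$. Then $E$ acts isometrically on a Hadamard space with a point $o$ such that
$$
\forall\, x\in E,\qquad\inf_{y\in E}d(f(y+x),f(y))\le\ell_o(x)\le\sup_{y\in E}d(f(y+x),f(y)).
$$
\end{lemma}

\begin{proof}
Let $\mathsf M$ be an invariant mean on the bounded functions on the discrete abelian group $E$. On the set of maps $h:E\to\HH$ with $\sup_yd(h(y),f(y))<\infty$, define
$$
D(h,h')^2=\mathsf M\big(y\mapsto d(h(y),h'(y))^2\big).
$$
This is a pseudometric, and pointwise midpoints satisfy~\eqref{eq:cat} because $\mathsf M$ is linear and positive. The completion of the associated metric space is therefore a Hadamard space. Translations preserve the set, by the hypothesis, and they preserve $D$. Take $o=f$.
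\end{proof}

Every $\KK$-valued random variable $W$ has a barycenter $b$, which satisfies the variance inequality \cite[Proposition~4.4]{Stu03}
\begin{equation}\label{eq:var}
\forall\, z\in\KK,\qquad\E D(W,z)^2\ge\E D(W,b)^2+D(b,z)^2 .
\end{equation}
Fix $o\in\KK$. For a finite, possibly empty, sequence $\vv=(v_1,\ldots,v_n)$ in $E$, put $S=\sum\e_iv_i$ and $S'=\sum\e_i'v_i$. Let $b(\vv)$ be the barycenter of $S\cdot o$, and let $V(\vv)=\E D(S\cdot o,b(\vv))^2$.

\begin{lemma}\label{lem:var}
For every $\vv$ and all $x,w\in E$, the point $b=b(\vv)$ satisfies
\begin{gather}
V(\vv)\le\frac12\E\,\ell_o(S-S')^2,\label{eq:V1}\\
|\ell_o(x)-\ell_b(x)|\le2\sqrt{V(\vv)},\label{eq:V2}\\
V(\vv,w)\ge V(\vv)+\frac14\ell_b(2w)^2 .\label{eq:V3}
\end{gather}
\end{lemma}

\begin{proof}
Averaging~\eqref{eq:var} over $z=S'\cdot o$ gives~\eqref{eq:V1}. The points $S\cdot o$ and $(S+x)\cdot o$ are at distance $\ell_o(x)$ from each other, and their distances to $b$ and $x\cdot b$, respectively, both equal $D(S\cdot o,b)$. Hence $|\ell_o(x)-\ell_b(x)|\le2D(S\cdot o,b)$, and taking expectations gives~\eqref{eq:V2}. The barycenter of $(S\pm w)\cdot o$ is $(\pm w)\cdot b$. So, by~\eqref{eq:var} and the triangle inequality, every $z\in\KK$ satisfies
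$$
\frac12\sum_\pm\E D((S\pm w)\cdot o,z)^2\ge V(\vv)+\frac12\sum_\pm D((\pm w)\cdot b,z)^2\ge V(\vv)+\frac14\ell_b(2w)^2 .
$$
Taking $z=b(\vv,w)$ gives~\eqref{eq:V3}.
\end{proof}

Suppose now that $E$ satisfies~\eqref{eq:gap} with some $g>\sqrt2$. Subdividing segments shows that Lemma~\ref{lem:action} applies. It yields an action with
$$
\ell_o(x)\le1+\|x\|\quad\text{for all }x,\qquad\text{and}\qquad\ell_o(x)\ge g\quad\text{if }\|x\|\ge R .
$$
Fix $\sigma\in(0,\frac18]$ for which $c=g-\sqrt2(1+2\sigma)$ is positive. Call $\vv$ \emph{small} if $\E\|S\|^2\le\sigma^2$. For small $\vv$, inequality~\eqref{eq:V1} gives $V(\vv)\le\frac12(1+2\sigma)^2$. By~\eqref{eq:V2} it follows that
\begin{equation}\label{eq:small}
V(\vv)\le1,\qquad\ell_{b(\vv)}(x)\le3+\|x\|,\qquad\text{and}\qquad\ell_{b(\vv)}(x)\ge c\quad\text{if }\|x\|\ge R .
\end{equation}
This is the only place where the threshold $\sqrt2$ is used.

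\begin{lemma}\label{lem:max}
In this setting, let $p\ge1$ and $\eta>0$, and write $s(\vv)=\sum\|v_i\|^p$. Let $\mathcal V$ be a family of finite sequences in $E$ that contains the empty one. Assume that every $\vv\in\mathcal V$ with $s(\vv)\le2\eta^p$ is small. Then for each $m\in\N$ there is a small $\vv_m\in\mathcal V$ such that $b_m=b(\vv_m)$ satisfies
\begin{equation}\label{eq:holder}
\ell_{b_m}(2w)^2\le8\eta^{-p}\|w\|^p+\frac4m\qquad\text{whenever }\|w\|\le\eta\text{ and }(\vv_m,w)\in\mathcal V .
\end{equation}
\end{lemma}

\begin{proof}
Consider $J(\vv)=V(\vv)-2\eta^{-p}s(\vv)$ on $\{\vv\in\mathcal V:s(\vv)\le2\eta^p\}$. Its supremum $J^*$ lies in $[0,1]$. Choose $\vv_m$ with $J(\vv_m)\ge J^*-\frac1m$. Then $2\eta^{-p}s(\vv_m)\le V(\vv_m)+1\le2$, so $s(\vv_m)\le\eta^p$. For $w$ as in~\eqref{eq:holder}, the sequence $(\vv_m,w)$ is therefore in the domain of $J$. By~\eqref{eq:V3},
$$
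\frac1m\ge J(\vv_m,w)-J(\vv_m)\ge\frac14\ell_{b_m}(2w)^2-2\eta^{-p}\|w\|^p .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:kernel}(3), applied to the graph of distinct pairs at distance at most $1$, shows that $\g(F)\ge\sqrt2$. Condition (4) implies (2) and (3). After rescaling the source and the target, each of (2) and (3) gives $\g(F)=\infty$. The dichotomy and the equivalences thus follow once we show that (1) implies (4).

Assume (1), and use the setting above with $E=F$. Given $a\in(0,p_F)$, choose $p>a$ such that $F$ has type $p$, say with constant $T$. Apply Lemma~\ref{lem:max} to the family of all finite sequences, with $\eta=\sigma/(2^{1/p}T)$. Define
$$
k(x)=\lim_{m\to\U}\ell_{b_m}(x)^2 ,
$$
which is finite by~\eqref{eq:small}. The kernel $k(x-y)$ is Hadamard by Lemma~\ref{lem:kernel}(1). By~\eqref{eq:holder} and~\eqref{eq:small}, we have $k(x)\le8(2\eta)^{-p}\|x\|^p$ if $\|x\|\le2\eta$, and $k(x)\ge c^2$ if $\|x\|\ge R$. Since $\sqrt k$ is even and subadditive, $k$ is continuous.

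Put $\kappa=2-2\cos\min\{\sqrt k,\pi\}$. The kernel $\kappa(x-y)$ is Hadamard by Lemma~\ref{lem:kernel}(2). As $\kappa\le\min\{k,4\}$, there are $c_1,C_1>0$ with
$$
c_1\mathbf 1_{\{\|x\|\ge R\}}\le\kappa(x)\le C_1\min\{\|x\|^p,1\}.
$$
The function $N(x)=\int_0^\infty\kappa(tx)\,t^{-1-a}\ud t$ therefore satisfies
$$
\frac{c_1}{aR^a}\|x\|^a\le N(x)\le C_1\Big(\frac1{p-a}+\frac1a\Big)\|x\|^a .
$$
The kernel $N(x-y)$ is Hadamard by Lemma~\ref{lem:kernel}(1), so $F$ has $\Ha a$.

For the last assertion, suppose that $F$ has $\Ha a$ with $a>1$. Lemma~\ref{lem:action} gives an action with $\|x\|^a\le\ell_o(x)^2\le C\|x\|^a$. By~\eqref{eq:enflo},
\begin{equation}\label{eq:mtype}
\E\Big\|\sum_{k=1}^n\e_kv_k\Big\|^a\le C\sum_{k=1}^n\E\|v_k\|^a\qquad\text{for all predictable }v_1,\ldots,v_n .
\end{equation}
Taking equal deterministic vectors shows that $a\le2$. Kahane's inequality then shows that $F$ has type $a$, so $a\le p_F$.
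\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lin}]
That (2) implies (1) is immediate. For the converse, fix a finite set $\{x_1,\ldots,x_n\}\subseteq F$. Suppose that no Hadamard kernel on it lies in the compact box of symmetric kernels
$$
\big\{K:\ \|x_i-x_j\|^a\le K(x_i,x_j)\le C\|x_i-x_j\|^a\text{ for all }i,j\big\}.
$$
Some functional $\sum(B_{ij}-A_{ij})K(x_i,x_j)$, with $A,B$ symmetric, nonnegative and disjointly supported, is then nonnegative on all Hadamard kernels and negative on the box. So $(A,B)$ is a Hadamard inequality. Evaluating at the corner of the box that is minimal on the support of $A$ and maximal on the support of $B$ contradicts (1). Thus every finite subset of $F$ carries a suitable kernel. Compactness and Lemma~\ref{lem:kernel}(1) give (2).

If $K$ is a Hadamard kernel on $F$ that is comparable to $\|x-y\|^a$, then $\sum_jK(x_j,y_j)$ is one on $\ell_a(F)$ that is comparable to $\sum_j\|x_j-y_j\|^a$. Hence (2) implies (3).

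Assume (3), and use the setting of Lemma~\ref{lem:max} with $E=\ell_a(F)$, $p=a$ and $\eta=2^{-1/a}\sigma$. Write $x\otimes e_j$ for the vector whose only nonzero entry is $x$, in position $j$. Let $\mathcal V$ consist of the sequences $(x_1\otimes e_{j_1},\ldots,x_n\otimes e_{j_n})$ with distinct positions. For these $\|S\|^a=s(\vv)$, so the lemma applies. Define
$$
\forall\, x\in F,\qquad k(x)=\lim_{m\to\U}\lim_{j\to\U}\ell_{b_m}(x\otimes e_j)^2 .
$$
The kernel $k(x-y)$ is Hadamard. Each $\vv_m$ uses finitely many positions, so~\eqref{eq:holder} gives $k(x)\le8(2\eta)^{-a}\|x\|^a$ for $\|x\|\le\eta$.

For the reverse bound, let $0<\|x\|\le\eta$ and put $n=\lceil(R/\|x\|)^a\rceil\le2(R/\|x\|)^a$. If $j_1,\ldots,j_n$ are distinct, then $\|\sum_i\e_ix\otimes e_{j_i}\|\ge R$. By~\eqref{eq:small} and~\eqref{eq:enflo},
$$
c^2\le\E\,\ell_{b_m}\Big(\sum_{i=1}^n\e_ix\otimes e_{j_i}\Big)^2\le\sum_{i=1}^n\ell_{b_m}(x\otimes e_{j_i})^2 .
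$$
Hence $\ell_{b_m}(x\otimes e_j)^2\ge c^2/n$ for all but at most $n-1$ positions $j$, and so $k(x)\ge\frac12c^2R^{-a}\|x\|^a$. It follows that $\lim_{r\to\U}r^ak((x-y)/r)$ is a Hadamard kernel that is comparable to $\|x-y\|^a$ on all of $F$. This is (2).
\end{proof}

\section{Proof of Theorem~\ref{thm:nc} and its consequences}

We place $\A$ in a unipotent subgroup of $\mathrm{GL}_2(\A)$ and let it act on the positive cone. The resulting distance is a trace of a function of $|x-y|$ that is quadratic near zero and grows like $\log^2$. Integration over scales turns this function into a power. The geometry of the positive cone is known (see~\cite{AL06} for finite algebras), and we include the short argument that we need.

\begin{lemma}\label{lem:arsinh}
Let $\tau$ be a finite faithful normal trace on a von Neumann algebra $\A$. Then $\tau(\arsinh^2|x-y|)$ is a Hadamard kernel on $\A$.
\end{lemma}

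\begin{proof}
Equip $\mathsf M_2(\A)$ with the trace $\rho=\frac18\mathrm{Tr}\otimes\tau$ and the associated norm $\|\cdot\|_2$. Let $\mathcal P$ be its set of positive invertible elements. Give a piecewise $C^1$ curve $\gamma$ in $\mathcal P$ the speed
$$
\|\gamma^{-1/2}\dot\gamma\gamma^{-1/2}\|_2=\rho(\gamma^{-1}\dot\gamma\gamma^{-1}\dot\gamma)^{1/2},
$$
and let $d$ be the resulting length distance. By the trace property, $P\mapsto uPu^*$ is an isometry for every invertible $u$.

Write $\gamma=e^h$. The commutator $\Delta=[h,\cdot]$ is a bounded self-adjoint operator on $L_2(\rho)$, and
$$
\gamma^{-1/2}\dot\gamma\gamma^{-1/2}=\int_{-1/2}^{1/2}e^{sh}\dot he^{-sh}\ud s=\Big(\int_{-1/2}^{1/2}\cosh(s\Delta)\ud s\Big)\dot h .
$$
Since $\cosh\ge1$, the speed is at least $\|\dot h\|_2$. Hence $d(P,Q)\ge\|\log P-\log Q\|_2$. The curve $t\mapsto P^t$ shows that equality holds when $Q=1$. Every pair of points is carried by an isometry of the above form to a pair $P,P^{-1}$, and $d(P,P^{-1})=2\|\log P\|_2$. For all $Q\in\mathcal P$,
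$$
d(Q,P)^2+d(Q,P^{-1})^2\ge\|\log Q-\log P\|_2^2+\|\log Q+\log P\|_2^2=2d(Q,1)^2+\frac12d(P,P^{-1})^2 .
$$
This is~\eqref{eq:cat} with midpoint $1$. The completion of $\mathcal P$ is therefore a Hadamard space.

For $x\in\A$ define
$$
u(x)=\begin{pmatrix}1&2x\\0&1\end{pmatrix}\qquad\text{and}\qquad f(x)=u(x)u(x)^*\in\mathcal P .
$$
As $u(x+y)=u(x)u(y)$, we have $d(f(x),f(y))=\|\log f(z)\|_2$ with $z=x-y$. Since $\A$ is finite, $z=w|z|$ for a unitary $w$. Then $f(z)$ is conjugate to $f(|z|)$ by the unitary $\mathrm{diag}(w,1)$. For a scalar $s\ge0$, the matrix $f(s)$ has determinant $1$ and trace $2+4s^2$, so its eigenvalues are $e^{\pm2\arsinh s}$. Thus $\mathrm{Tr}\,(\log f(s))^2=8\arsinh^2s$. The spectral theorem for $|z|$ now gives $\|\log f(z)\|_2^2=\tau(\arsinh^2|z|)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nc}]
The case $p=2$ is trivial. For $0<p<2$ the integral $c_p=\int_0^\infty t^{-1-p}\arsinh^2t\ud t$ converges. If $\tau$ is as in Lemma~\ref{lem:arsinh}, then by Tonelli's theorem
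$$
\forall\, x,y\in\A,\qquad\|x-y\|_p^p=\frac1{c_p}\int_0^\infty\tau\big(\arsinh^2|tx-ty|\big)\frac{\ud t}{t^{1+p}} .
$$
So $\|x-y\|_p^p$ is a Hadamard kernel on $\A$, and by density on $L_p(\A,\tau)$. Taking $\A$ to be a matrix algebra, this already covers $\mathsf S_p$.

For general $\A$ it suffices, by Lemma~\ref{lem:kernel}(1), to treat a finite subset of $L_p(\A)$. After compressing by the join of the left and right supports of its elements, we may assume that $\A$ is $\sigma$-finite. Haagerup's reduction theorem \cite[Theorem~3.1]{HJX10} states that $L_p(\A)$ is then isometric to a subspace of the closure of an increasing union of spaces isometric to $L_p(\A_n,\tau_n)$, where each $\tau_n$ is a finite faithful normal trace. Our kernel is thus a pointwise limit of Hadamard kernels.
\end{proof}

We next prove the linear consequences. The decoupling inequalities come from the following lemma.

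\begin{lemma}\label{lem:dec}
Suppose that $F$ acts isometrically on a Hadamard space $(\KK,D)$, and let $o\in\KK$. Every predictable sequence in $F$ satisfies
$$
\E\,\ell_o\Big(2\sum_{k=1}^n\e_kv_k\Big)^2\le8\,\E\,\ell_o\Big(\sum_{k=1}^n\e_k'v_k\Big)^2 .
$$
\end{lemma}

\begin{proof}
Put $o_0=o$, and let $o_k$ be the midpoint of $v_k\cdot o_{k-1}$ and $(-v_k)\cdot o_{k-1}$. Then $o_k$ depends only on $\e_1,\ldots,\e_{k-1}$. Write
$$
\alpha^2=\E D(o,o_n)^2,\qquad\beta^2=\frac14\sum_{k=1}^n\E\,\ell_{o_{k-1}}(2v_k)^2,\qquad q_k=\E D\Big(o,\Big(\sum_{i>k}\e_i'v_i\Big)\cdot o_k\Big)^2 .
$$
Apply~\eqref{eq:cat} to the midpoint $o_k$, with $z=(-\sum_{i>k}\e_i'v_i)\cdot o$, and take expectations. This gives $q_k+\frac14\E\,\ell_{o_{k-1}}(2v_k)^2\le q_{k-1}$. Summing over $k$,
\begin{equation}\label{eq:telescope}
\alpha^2+\beta^2\le q_0=\E\,\ell_o\Big(\sum_{k=1}^n\e_k'v_k\Big)^2 .
\end{equation}

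Convexity of the distance in $\KK$ gives $\ell_{o_k}(x)\le\ell_{o_{k-1}}(x)$ for every $x\in F$. Let $M_k=2\sum_{i\le k}\e_iv_i$. The sign $\e_k$ is independent of $(o_{k-1},v_k,M_{k-1})$, so~\eqref{eq:par} yields
$$
\E\,\ell_{o_k}(M_k)^2\le\E\,\ell_{o_{k-1}}(M_{k-1}+2\e_kv_k)^2\le\E\,\ell_{o_{k-1}}(M_{k-1})^2+\E\,\ell_{o_{k-1}}(2v_k)^2 .
$$
Hence $\E\,\ell_{o_n}(M_n)^2\le4\beta^2$. Since $\ell_o\le2D(o,o_n)+\ell_{o_n}$, we obtain
$$
\E\,\ell_o(M_n)^2\le(2\alpha+2\beta)^2\le8(\alpha^2+\beta^2),
$$
and~\eqref{eq:telescope} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
For cotype, use the setting of~\eqref{eq:small} with $E=F$. Let $\vv=(v_1,\ldots,v_n)$ be a small sequence of nonzero vectors. By Jensen's inequality its initial segments are small, and $\|v_k\|\le\sigma$ for all $k$. Put $z_k=b(v_1,\ldots,v_{k-1})$. By~\eqref{eq:V3} and~\eqref{eq:small},
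$$
\sum_{k=1}^n\ell_{z_k}(2v_k)^2\le4V(\vv)\le4 .
$$
The integer $m_k=\lceil R/(2\|v_k\|)\rceil$ is at most $R/\|v_k\|$, and $c\le\ell_{z_k}(2m_kv_k)\le m_k\ell_{z_k}(2v_k)$. Therefore $\sum\|v_k\|^2\le4R^2/c^2$. By homogeneity, $F$ has cotype $2$ with constant at most $2R/(c\sigma)$.

If $0<a<p_F$, then Theorem~\ref{thm:main} and Lemma~\ref{lem:action} give an action for which $\ell_o(x)^2$ is comparable to $\|x\|^a$. Lemma~\ref{lem:dec} then gives~\eqref{eq:dec}. If also $a>1$, then~\eqref{eq:mtype} holds. By Pisier's renorming theorem~\cite{Pis75}, this inequality for dyadic martingales implies that $F$ has an equivalent norm with modulus of smoothness of power type $a$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mixed}]
The space $F=L_q(\A)$ contains $\ell_q$ isometrically. Suppose that $\ell_p(F)$ embeds coarsely into a Hadamard space. Then $F$ has cotype $2$ by Theorem~\ref{thm:linear}, so $q\le2$. It also has $\Ha p$ by Theorem~\ref{thm:lin}, so $p\le p_F\le q$ by Theorem~\ref{thm:main}.

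Conversely, let $p\le q\le2$. By Theorem~\ref{thm:nc}, $F$ has $\Ha q$. By Theorem~\ref{thm:main} it follows that $p_F\ge q$ and that $F$ has $\Ha p$. Now apply Theorem~\ref{thm:lin}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nc}]
Let $f$ be the map of Theorem~\ref{thm:nc}. Lemmas~\ref{lem:action} and~\ref{lem:dec} use only the additive group of the space, so they apply to $L_p(\A)$ for every $p>0$. The first gives an action with $\ell_o(x)^2=\|x\|_p^p$, and the second then gives~\eqref{eq:ncdec}. For every $z\in\HH$,
$$
\E\|Z-Z'\|_p^p=\E d(f(Z),f(Z'))^2\le4\,\E d(f(Z),z)^2=2\,\E\big[d(f(X),z)^2+d(f(Y),z)^2\big].
$$
So~\eqref{eq:coupling} follows from~\eqref{eq:bary}. Equality holds when $X,Y$ are uniform on $\{0,v\}$ and $Z'=v-Z$.
\end{proof}

\begin{remark}\label{rem:notHilbert}
We recall why $\mathsf S_p$ does not embed coarsely into a Hilbert space when $1\le p<2$. By \cite{Ran06,Nik72}, such an embedding would make $\mathsf S_p$ isomorphic to a subspace of $L_{1/2}$. In $L_{1/2}$, Khintchine's inequality shows that $\E\|\sum_{i,j\le n}\e_i\e_j'\theta_{ij}x_{ij}\|$ is independent of the signs $\theta_{ij}$, up to universal factors. Following~\cite{Pis78}, let $x_{ij}$ be the matrix units of $\mathsf S_p$. The expectation then equals $n$ if all $\theta_{ij}=1$, and it equals $n^{1/2+1/p}$ if $(\theta_{ij})$ is a Walsh matrix.

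On the other hand, the proof of Theorem~\ref{thm:nc} embeds the $\frac p2$-snowflake of any finite subset of $\mathsf S_p$, with distortion arbitrarily close to $1$, into a finite product of rescaled symmetric spaces $\mathrm{GL}_n(\mathbb C)/\mathrm U_n$. For the Schatten classes, Riemannian targets therefore suffice.
\end{remark}

\begin{thebibliography}{AMM85}

\bibitem[AMM85]{AMM85} I.~Aharoni, B.~Maurey and B.~S.~Mityagin, Uniform embeddings of metric spaces and of Banach spaces into Hilbert spaces, \emph{Israel J. Math.} 52 (1985).

\bibitem[ANN18]{ANN18} A.~Andoni, A.~Naor and O.~Neiman, Snowflake universality of Wasserstein spaces, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 51 (2018).

\bibitem[AL06]{AL06} E.~Andruchow and G.~Larotonda, Nonpositively curved metric in the positive cone of a finite von Neumann algebra, \emph{J. London Math. Soc.} 74 (2006).

\bibitem[Bac23]{Bac23} M.~Ba\v{c}\'ak, Old and new challenges in Hadamard spaces, \emph{Jpn. J. Math.} 18 (2023).

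\bibitem[BH99]{BH99} M.~R.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[CV11]{CV11} S.~Cox and M.~Veraar, Vector-valued decoupling and the Burkholder--Davis--Gundy inequality, \emph{Illinois J. Math.} 55 (2011).

\bibitem[EMN19]{EMN19} A.~Eskenazis, M.~Mendel and A.~Naor, Nonpositive curvature is not coarsely universal, \emph{Invent. Math.} 217 (2019).

\bibitem[Gar90]{Gar90} D.~J.~H.~Garling, Random martingale transform inequalities, in \emph{Probability in Banach spaces 6}, Birkh\"auser, 1990.

\bibitem[Gro93]{Gro93} M.~Gromov, Asymptotic invariants of infinite groups, in \emph{Geometric group theory, Vol.~2}, Cambridge Univ. Press, 1993.

\bibitem[HJX10]{HJX10} U.~Haagerup, M.~Junge and Q.~Xu, A reduction method for noncommutative $L_p$-spaces and applications, \emph{Trans. Amer. Math. Soc.} 362 (2010).

\bibitem[Kal85]{Kal85} N.~J.~Kalton, Banach spaces embedding into $L_0$, \emph{Israel J. Math.} 52 (1985).

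\bibitem[Kon12]{Kon12} T.~Kondo, CAT(0) spaces and expanders, \emph{Math. Z.} 271 (2012).

\bibitem[NO19]{NO19} A.~Naor and K.~Oleszkiewicz, Moments of the distance between independent random vectors, arXiv:1905.01274.

\bibitem[Nik72]{Nik72} E.~M.~Nikishin, A resonance theorem and series in eigenfunctions of the Laplace operator, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 36 (1972).

\bibitem[Pis75]{Pis75} G.~Pisier, Martingales with values in uniformly convex spaces, \emph{Israel J. Math.} 20 (1975).

\bibitem[Pis78]{Pis78} G.~Pisier, Some results on Banach spaces without local unconditional structure, \emph{Compositio Math.} 37 (1978).

\bibitem[PX87]{PX87} G.~Pisier and Q.~Xu, Random series in the real interpolation spaces between the spaces $v_p$, in \emph{Geometrical aspects of functional analysis}, Lecture Notes in Math. 1267, Springer, 1987.

\bibitem[PX03]{PX03} G.~Pisier and Q.~Xu, Non-commutative $L^p$-spaces, in \emph{Handbook of the geometry of Banach spaces, Vol.~2}, North-Holland, 2003.

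\bibitem[Ran06]{Ran06} N.~L.~Randrianarivony, Characterization of quasi-Banach spaces which coarsely embed into a Hilbert space, \emph{Proc. Amer. Math. Soc.} 134 (2006).

\bibitem[Sch38]{Sch38} I.~J.~Schoenberg, Metric spaces and positive definite functions, \emph{Trans. Amer. Math. Soc.} 44 (1938).

\bibitem[Stu03]{Stu03} K.-T.~Sturm, Probability measures on metric spaces of nonpositive curvature, \emph{Contemp. Math.} 338 (2003).

\bibitem[Toy24]{Toy24} T.~Toyoda, The Andoni--Naor--Neiman inequalities and isometric embeddability into a CAT(0) space, arXiv:2404.13871.

\end{thebibliography}

\end{document}
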